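\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\e{\epsilon}
\def\cK{{\mathcal K}}
\def\T{\mathbb{T}}
\def\Pr{\mathbb{P}}
\def\E{\mathbb{E}}
\def\I{\mathbb{I}}

\title{A short proof of a sharp lower bound on the length of the\\ longest cycle in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anastos proved that $G(n,(1+\e)/n)$ w.h.p.\ contains a cycle of length at least $1.581\e^2n$, provided that $\e^3n\to\infty$ and $\e$ is below a small constant. We give a short proof of this theorem which analyses no random process and needs no numerical computation. The proof replaces $1.581$ by any constant smaller than $\frac34+\frac{\pi}{2\sqrt3}=1.6568\ldots$, and this is best possible.
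\end{abstract}

\section{Introduction}

We write $G(n,p)$ for the random graph on $[n]$ in which pairs of vertices are joined independently with probability $p$, and $L(G)$ for the number of edges in a longest cycle of $G$. Answering a question of Erd\H{o}s, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} showed that for every $c>1$ the quantity $L(G(n,c/n))$ is linear in $n$ w.h.p.\footnote{That is, with probability tending to $1$.} Later estimates have come from three methods.

The first method, due to Bollob\'as \cite{Bol}, looks for a large Hamiltonian subgraph and is suited to large $c$. With it Anastos and Frieze \cite{AF} proved that $L(G(n,c/n))/n$ converges when $c$ is large enough, and Anastos \cite{Anote} proved this for $c\geq20$.

The second method is Depth First Search. For $c=1+\e$ it gives a very short proof that there is a cycle with length of order $\e^2n$ \cite{KS}, but the path found by the search has only about $\e^2n$ vertices \cite{EFM}.

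The third method uses the kernel of the giant component, the multigraph obtained from its $2$-core by suppressing the vertices of degree $2$. For $\e\to0$ and $\e^3n\to\infty$, \L{}uczak \cite{Luc} showed in this way that $L(G(n,(1+\e)/n))/(\e^2n)$ w.h.p.\ lies between $4/3-o(1)$ and $2+o(1)$. Kemkes and Wormald \cite{KW} lowered the upper constant to $1.7395$. Anastos \cite{A} raised the lower constant to $4\alpha/3\geq1.581$, for all $\e$ up to a small constant $\e_0$. Here $\alpha\approx1.186$ is computed numerically from a system of differential equations. Diskin and Elboim \cite{DE} have a short argument that gives $1.46$. Finding the correct constant is Open Question 5.1.3 in Krivelevich's notes \cite{Kri}. Let
\[
c^*=\frac34+\frac{\pi}{2\sqrt3}=1.6568\ldots.
\]

\begin{theorem}\label{thm:main}
For every $c<c^*$ there exists $\e_0>0$ such that the following holds. If $\e=\e(n)\leq\e_0$ and $\e^3n\to\infty$, then w.h.p.\ $L(G(n,(1+\e)/n))\geq c\e^2n$.
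\end{theorem}

Taking $c=1.65>4\alpha/3$ gives the main theorem of \cite{A} in its full range. A short additional argument shows that no constant larger than $c^*$ is possible.

\begin{theorem}\label{thm:sharp}
If $\e\to0$ and $\e^3n\to\infty$, then w.h.p.\ $L(G(n,(1+\e)/n))=(c^*+o(1))\e^2n$.
\end{theorem}

\subsection{Anastos's lower bound}

The kernel is close to a random cubic graph on $4\e^3n/3$ vertices. Its edges stand for paths whose lengths, multiplied by $\e$, are close to independent $Exp(1)$ weights (exponential with mean $1$). So one looks for a heavy cycle in a randomly weighted cubic graph. Anastos runs a greedy algorithm of Karp--Sipser type to build a heavy family of disjoint paths, and then joins the paths using reserved random edges, as in \cite{AKS}. Most of his proof is spent on controlling the algorithm and tracking it with the differential equation method. We keep the reduction to the kernel and the idea of joining paths, but we find the paths without running an algorithm.

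\subsection{Sketch of the proof of Theorem \ref{thm:main}}

In a cubic graph, an edge set is a union of disjoint cycles exactly when its complement has odd degree at every vertex. We therefore look for a light edge set with all degrees odd. On the infinite cubic tree we write down such a set, using an explicit probability distribution. For each edge we then take the conditional probability that it lies in this set, given the weights near it. These numbers are local, so they can be copied to the kernel, where they form an approximate fractional solution. A theorem of Edmonds and Johnson \cite{EJ} rounds this solution at no extra cost. The complement of the resulting set gives a small family of heavy paths and cycles, which one round of sprinkling merges into a long cycle.

The plan of building an invariant solution on a tree from a distributional fixed point, and passing to finite graphs through fractional solutions, is Aldous's, from his work on the random assignment problem \cite{Ald92,Ald01}. Related recursions for matchings in random regular graphs appear in \cite{GNS,PPS}. Our recursion is the zero temperature form of the equations that Marinari and Semerjian \cite{MS} used, non-rigorously, to count cycles, and its basic operation is the min-sum rule of coding theory. What we add is its explicit solution and the use of parity rounding. We never need to know whether the recursion converges or whether its fixed point is unique.

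\subsection{Organization of the paper}

Section \ref{sec:kernel} recalls the structure of the giant component. In Section \ref{sec:odd} we find the heavy paths and cycles in the kernel, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main}. The upper bound in Theorem \ref{thm:sharp} is proved in Appendix \ref{app:upper} and is not used elsewhere.

For a function $f$ and a set $S$ we write $f(S)=\sum_{s\in S}f_s$. For a vertex set $S$ we let $\partial S$ be the set of edges with exactly one end in $S$. Constants in $O(\cdot)$ are absolute.

\section{The kernel of a random graph}\label{sec:kernel}

We use the description of the giant component due to Ding, Kim, Lubetzky and Peres \cite[Theorem 2]{DKLP} for $\e\to0$, and to Ding, Lubetzky and Peres \cite[Theorem 1]{DLP} for constant $\e$.

\begin{theorem}[\cite{DKLP,DLP}]\label{thm:model}
Suppose that either $\e>0$ is constant, or $\e\to0$ and $\e^3n\to\infty$. Let $\mu<1$ satisfy $\mu e^{-\mu}=(1+\e)e^{-(1+\e)}$ and generate $H$ as follows.
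\begin{enumerate}[(i)]
\item Let $\Lambda$ be normal with mean $1+\e-\mu$, and with variance $1/n$ in the first case and $1/(\e n)$ in the second. Let $D_1,\dots,D_n$ be independent Poisson$(\Lambda)$ variables, conditioned on $\sum_uD_u\I(D_u\geq3)$ being even. Let $\cK$ be the random multigraph, in the configuration model, whose degrees are those $D_u$ that are at least $3$.
\item Replace the edges of $\cK$ by paths whose lengths are independent, each exceeding $j$ with probability $\mu^j$ for $j=0,1,\dots$.
\item Attach an independent Poisson$(\mu)$ Galton--Watson tree to every vertex.
\end{enumerate}
Then every graph property that holds w.h.p.\ for $H$ holds w.h.p.\ for the largest component of $G(n,(1+\e)/n)$.
\end{theorem}

Write $\cK=(V,E)$ and $N=|V|$. For small $\e$ we have $\mu=1-\e+O(\e^2)$, so w.h.p.\ $\Lambda=(2+O(\e)+o(1))\e$. A Poisson$(\Lambda)$ variable $D$ satisfies $\Pr(D=3)=(1+O(\Lambda))\Lambda^3/6$ and $\E[D^2\I(D\geq4)]=O(\Lambda^4)$, and the parity condition in (i) has probability at least $1/2$. Hence by Chebyshev's inequality, w.h.p.
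\begin{equation}\label{eq:size}
N=\big(\tfrac43+O(\e)+o(1)\big)\e^3n\qquad\text{and}\qquad|E|=\big(\tfrac32+O(\e)+o(1)\big)N.
\end{equation}
We generate the lengths in (ii) as $\lceil w_e/\lambda\rceil$, where the \emph{weights} $w_e$, $e\in E$, are independent $Exp(1)$ variables and $\lambda=-\log\mu=(1+O(\e))\e$.

Let $\T$ be the infinite cubic tree. The \emph{$R$-neighbourhood} of a vertex or an edge is the subgraph induced by the vertices within distance $R$ of it. We call a neighbourhood in $\cK$ \emph{tree-like} if it is a tree and all its vertices have degree $3$ in $\cK$. It is then isomorphic to the corresponding neighbourhood in $\T$.

\begin{lemma}\label{lem:treelike}
Fix $R\geq1$ and $\gamma>0$. Let $\cK$ be drawn from the configuration model with $N\to\infty$ vertices, minimum degree at least $3$ and at most $(3/2+\gamma)N$ edges. Then w.h.p.\ all but at most $2^{R+4}\gamma N$ vertices have a tree-like $R$-neighbourhood.
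\end{lemma}

\begin{proof}
Since $\sum_v(d(v)-3)\leq2\gamma N$, the degrees larger than $3$ sum to at most $8\gamma N$. So at most $2^{R+3}\gamma N$ vertices lie within distance $R$ of a vertex of degree larger than $3$. Any other exceptional vertex has in its $R$-neighbourhood a cycle of length $j\leq2R+1$ on vertices of degree $3$ (loops and double edges count as cycles). For each $j$ the expected number of these cycles is at most $(6N)^j/(3N-2j)^j$, which is bounded, and each cycle accounts for a bounded number of vertices. Markov's inequality finishes the proof.
\end{proof}

\section{Light subgraphs with odd degrees}\label{sec:odd}

Let $\beta=\frac58-\frac{\pi}{4\sqrt3}$, so that $c^*=2(1-\beta)$. This section proves the following lemma.

\begin{lemma}\label{lem:heavy}
For every $\eta>0$ there exists $\gamma>0$ such that the following holds. Let $\cK$ be as in Lemma \ref{lem:treelike}, with independent $Exp(1)$ edge weights. Then w.h.p.\ $\cK$ contains a family of at most $\eta N$ vertex disjoint paths and cycles whose total weight is at least $\big(\frac32(1-\beta)-\eta\big)N$.
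\end{lemma}

\subsection{The infinite cubic tree}

\begin{lemma}\label{lem:tree}
Independent $Exp(1)$ weights $w_e$ on the edges of $\T$ can be coupled with a random edge set $J^*$ so that
\begin{enumerate}[(a)]
\item the joint law of $(w,J^*)$ is invariant under the automorphisms of $\T$,
\item almost surely every vertex has odd degree in $J^*$,
\item $\E[w_e\I(e\in J^*)]=\beta$ for every edge $e$.
\end{enumerate}
\end{lemma}

For real numbers $a,b$ let
\[
a\circ b=\operatorname{sgn}(ab)\min\{|a|,|b|\}=\min\{a,b\}-\min\{0,a+b\}.
\]
The second expression explains the definition. If two edges at a vertex cost $a$ and $b$, and the vertex must have odd degree, then $a\circ b$ is the amount saved on these two edges by taking the third. For $t\geq0$ let
\[
A(t)=\frac{3e^t}{1+3e^{2t}}\qquad\text{and}\qquad B(t)=\frac1{1+3e^{2t}}.
\]
Both functions decrease to $0$, and $A(0)+B(0)=1$. So there is a continuous random variable $Y$ with $\Pr(Y>t)=A(t)$ and $\Pr(Y<-t)=B(t)$ for $t\geq0$. Let $X=Y\circ Y'$, where $Y'$ is an independent copy of $Y$.

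\begin{claim}\label{cl:fixed}
If $w\sim Exp(1)$ is independent of $X$, then $w-X$ has the same law as $Y$.
\end{claim}

\begin{proof}
We have $A=3e^tB$, $A^2=3B(1-B)$ and $B'=-2B(1-B)$. Hence for $t>0$,
\[
B-B'=A^2+B^2=\Pr(X>t)\qquad\text{and}\qquad A+A'=2AB=\Pr(X<-t).
\]
In terms of the distribution function $\Phi$ of $Y$, these identities say that $\Phi(s)+\Phi'(s)=\Pr(-X<s)$ for $s<0$ and for $s>0$ respectively. Multiplying by $e^s$ and integrating gives
\[
\Phi(s)=\int_0^\infty e^{-u}\,\Pr(-X<s-u)\,du=\Pr(w-X<s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
Let $D$ be a finite subtree of $\T$ with all degrees equal to $1$ or $3$. We define a variable $X_{uv}$ for each ordered pair $(u,v)$ of adjacent vertices of $D$. If $u$ is a leaf of $D$, then $X_{uv}$ is a copy of $X$, independent of the weights and of the other such copies. Otherwise $u$ has two further neighbours $a,b$, and we set
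\[
X_{uv}=(w_{au}-X_{au})\circ(w_{bu}-X_{bu}).
\]
By Claim \ref{cl:fixed}, adding two edges at a leaf of $D$ does not change the joint law of the variables already defined. Kolmogorov's extension theorem therefore defines all the variables $w_e$ and $X_{uv}$ on $\T$, with an invariant joint law. Let
\[
J^*=\{uv\in E(\T):w_{uv}<X_{uv}+X_{vu}\}.
\]
Then (a) holds.

For (b), let $v$ have neighbours $u_1,u_2,u_3$, and put $e_i=u_iv$ and $Y_i=w_{e_i}-X_{u_iv}$. The $Y_i$ are independent copies of $Y$, and $e_i\in J^*$ if and only if $Y_i<Y_j\circ Y_l$, where $\{i,j,l\}=\{1,2,3\}$. Almost surely we can relabel so that $0<|Y_1|<|Y_2|<|Y_3|$. Then
\[
e_1\in J^*\iff Y_2Y_3>0,\qquad e_2\in J^*\iff Y_2<0,\qquad e_3\in J^*\iff Y_3<0.
\]
Either one or three of these conditions hold.

For (c), let $e=uv$ and note that $w_e$, $X_{uv}$ and $X_{vu}$ are independent. If $w'$ is a further independent $Exp(1)$ variable, then $w_e+w'$ has density $te^{-t}$. By this and Claim \ref{cl:fixed},
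\[
\E\big[w_e\I(w_e<X_{uv}+X_{vu})\big]=\Pr(w_e+w'<X_{uv}+X_{vu})=\Pr(Y+Y'<0).
\]
The sum $Y+Y'$ is negative when its term of larger absolute value is negative. Substituting $b=B(t)$ and using $\int_0^{1/4}\sqrt{b(1-b)}\,db=\frac\pi{24}-\frac{\sqrt3}{32}$, we get
\[
\Pr(Y+Y'<0)=2\int_0^\infty(1-A-B)(-B')\,dt=2\int_0^{1/4}\Big(1-b-\sqrt{3b(1-b)}\Big)\,db=\beta.\qedhere
\]
\end{proof}

\subsection{Rounding}

Let $T$ be a set of evenly many vertices in a multigraph. A \emph{$T$-join} is an edge set in which the vertices of odd degree are exactly those of $T$. We use the following classical theorem (see also \cite[Chapter 29]{Sch}).

\begin{theorem}[Edmonds and Johnson \cite{EJ}]\label{thm:EJ}
Let $f_e\geq0$ be numbers on the edges such that $f(\partial S)\geq1$ whenever $|S\cap T|$ is odd. Then for any edge costs $c_e\geq0$ there is a $T$-join of total cost at most $\sum_ec_ef_e$.
\end{theorem}

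We need a version in which a vertex may have the wrong parity, at a price $k$.

\begin{lemma}\label{lem:round}
Let $(V,E)$ be a multigraph with weights $w_e\geq0$, and let $k\geq0$. Suppose that the numbers $x_e\geq0$ ($e\in E$) and $y_v\geq0$ ($v\in V$) satisfy
\begin{equation}\label{eq:feasible}
x(\partial S)+y(S)\geq1\qquad\text{for every $S\subseteq V$ of odd size.}
\end{equation}
Then there is $J\subseteq E$ such that the set $U$ of vertices with even degree in $J$ satisfies
\[
w(J)+k|U|\leq\sum_{e\in E}w_ex_e+k\,y(V).
\]
\end{lemma}

\begin{proof}
Add a new vertex $o$, joined to each $v\in V$ by an edge of cost $k$. Let $f_{ov}=y_v$, and for $e\in E$ let $f_e=x_e$ and $c_e=w_e$. Let $T$ be whichever of $V$ and $V\cup\{o\}$ has even size. Applying \eqref{eq:feasible} to the side of a cut that avoids $o$ verifies the hypothesis of Theorem \ref{thm:EJ}. Let $J$ be the part of the resulting $T$-join that lies in $E$. The rest of the $T$-join consists of the edges $ov$ with $v\in U$.
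\end{proof}

\subsection{Proof of Lemma \ref{lem:heavy}}\label{sub:heavy}

Fix an integer $k$ that is large in terms of $\eta$. Given numbers $x_e$ on the edges of a graph, call a vertex \emph{deficient} if it lies in a connected set $S$ of odd size at most $k^2$ with $x(\partial S)<1-k^{-2}$.

\medskip\noindent\textbf{A local rule on the tree.}
For an edge $e$ of $\T$, let $x_e^r$ be the conditional probability that $e\in J^*$, given the weights in the $r$-neighbourhood of $e$. Then $\E[w_ex_e^r]=\beta$ by Lemma \ref{lem:tree}(c). By martingale convergence, $x_e^r\to x_e^\infty:=\Pr(e\in J^*\mid w)$ almost surely as $r\to\infty$. If $S$ has finite odd size, then $|J^*\cap\partial S|$ is odd by Lemma \ref{lem:tree}(b), so $x^\infty(\partial S)\geq1$ almost surely. Only finitely many connected sets of size at most $k^2$ contain a given vertex. Hence we can fix $r$ so that each vertex of $\T$ is deficient for $x^r$ with probability at most $k^{-2}$.

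\medskip\noindent\textbf{Copying the rule to the kernel.}
By Lemma \ref{lem:tree}(a), $x_e^r$ is a function of the weighted $r$-neighbourhood of $e$, and this function can be taken to be the same for all $e$ and invariant under isomorphisms. Use it to define $x_e$ for each edge $e$ of $\cK$ whose $r$-neighbourhood is tree-like. Let $x_e=0$ for the other edges. Put $R=r+k^2$ and $\gamma=2^{-R-4}k^{-2}$. Call a vertex of $\cK$ \emph{bad} if it is deficient for $x$ or its $R$-neighbourhood is not tree-like.

By Lemma \ref{lem:treelike}, w.h.p.\ at most $N/k^2$ vertices have an $R$-neighbourhood that is not tree-like. Condition on such a $\cK$. Each of the other vertices is deficient with the same probability as in $\T$. The number of these that are deficient, and also $\sum_ew_ex_e$, are sums of $O(N)$ terms of bounded variance, each term independent of all but a bounded number of the others. So by Chebyshev's inequality, w.h.p.\ there are at most $3N/k^2$ bad vertices and $\sum_ew_ex_e\leq\beta|E|+o(N)$. Also, w.h.p.\ $w(E)\geq(3/2-o(1))N$ and $\sum_ew_e^2\leq4N$.

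\medskip\noindent\textbf{Applying Lemma \ref{lem:round}.}
Let $y_v=1$ if $v$ is bad and $y_v=k^{-2}$ otherwise, so that $y(V)\leq4N/k^2$. To check \eqref{eq:feasible}, let $|S|$ be odd. If $|S|\geq k^2$ or $S$ contains a bad vertex, then $y(S)\geq1$. Otherwise take a component $S'$ of $\cK[S]$ that has odd size. Its vertices are not deficient, so $x(\partial S)\geq x(\partial S')\geq1-k^{-2}$, while $y(S)\geq k^{-2}$. Thus Lemma \ref{lem:round} gives $J$ and $U$ with
\[
w(J)+k|U|\leq\big(\tfrac32\beta+O(1/k)\big)N.
\]

Let $W$ consist of $U$ and the bad vertices. Then $|W|=O(N/k)$, so at most $3|W|+2\gamma N=O(N/k)$ edges meet $W$. By the Cauchy--Schwarz inequality, their total weight is $O(N/\sqrt k)$. Let $F$ be the set of edges that are not in $J$ and do not meet $W$. Then
\[
w(F)\geq\big(\tfrac32(1-\beta)-O(1/\sqrt k)\big)N.
\]
A vertex outside $W$ has degree $3$ in $\cK$ and odd degree in $J$. So its degree in $F$ is at most $2$, and it equals $1$ only if the vertex has a neighbour in $W$. Hence $F$ is a vertex disjoint union of $O(N/k)$ paths and some cycles. The cycles avoid the bad vertices, so they are longer than $k$, and there are at most $N/k$ of them. For large $k$ this proves the lemma. \qed

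\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The following lemma is a standard application of Depth First Search, taken from Ben-Eliezer, Krivelevich and Sudakov \cite{BKS}. We include the proof.

\begin{lemma}\label{lem:dfs}
Let $1\leq t\leq m/4$. Suppose that a digraph on $m$ vertices has an arc from $I$ to $I'$ for all disjoint vertex sets $I,I'$ of size $t$. Then it has a directed cycle on at least $m-4t$ vertices.
\end{lemma}

\begin{proof}
Run Depth First Search. Each step moves one vertex from the unvisited set to the stack, or from the stack to the finished set. So at some moment the unvisited and finished sets have equal size. No arc goes from a finished vertex to an unvisited one, so this size is less than $t$. The stack is then a directed path on more than $m-2t$ vertices. An arc from its last $t$ vertices to its first $t$ vertices closes the required cycle.
\end{proof}

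Fix a small $\delta>0$. We will find $\e_0>0$ such that, for $\e\leq\e_0$ of either kind allowed in Theorem \ref{thm:model}, w.h.p.
\begin{equation}\label{eq:goal}
L\big(G(n,(1+\e+\delta\e)/n)\big)\geq(c^*-O(\delta))\e^2n.
\end{equation}
This implies Theorem \ref{thm:main}. Indeed, let $\e'(n)\leq\e_0$ satisfy $(\e')^3n\to\infty$. By passing to subsequences we may assume that $\e'$ converges to some $\e^*$. If $\e^*=0$, apply \eqref{eq:goal} with $\e=\e'/(1+\delta)$. If $\e^*>0$, apply it with the constant $\e=\e^*/(1+2\delta)$ and use monotonicity.

Put
\[
k=\lceil36\delta^{-3}\rceil,\qquad\eta=\delta/k^3,\qquad h=\lceil k^2/\e\rceil,\qquad s=k^2/(3\e^2).
\]
Take $\gamma$ from Lemma \ref{lem:heavy}, and let $\e_0$ be small in terms of $\delta$ and $\gamma$. The graph in \eqref{eq:goal} can be coupled to contain the union of independent graphs $G_1\sim G(n,(1+\e)/n)$ and $G_2\sim G(n,\delta\e/n)$.

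\medskip\noindent\textbf{Disjoint trees in $G_1$.}
We first work in the model $H$ of Theorem \ref{thm:model}. By \eqref{eq:size} and Lemma \ref{lem:heavy}, after step (ii) there are w.h.p.\ at most $\eta N$ disjoint paths and cycles that together have at least
\[
\big(\tfrac32(1-\beta)-\eta\big)N/\lambda\geq(c^*-O(\delta))\e^2n
\]
vertices. Cut them into \emph{segments}, which are disjoint paths with exactly $kh$ vertices. At most $\eta N\cdot kh=O(\delta\e^2n)$ vertices are left over.

Now attach the trees of step (iii). The number of vertices in one such tree has mean $(1-\mu)^{-1}$ and variance $\mu(1-\mu)^{-3}$. By Chebyshev's inequality, $h$ of them together have at least $h/(2(1-\mu))\geq s$ vertices, except with probability at most $4/(h(1-\mu))=O(k^{-2})$. Call a segment \emph{useful} if the trees on its first $h$ vertices and the trees on its last $h$ vertices both reach this total. Segments are useful independently of each other, and their number tends to infinity. So w.h.p.\ all but a $\delta$ fraction of them are useful.

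Consider each useful segment together with its attached trees. We have shown that, for a suitable integer
\[
m=(c^*-O(\delta))\frac{\e^2n}{kh}\geq\frac{\e^3n}{2k^3},
\]
the graph $H$ w.h.p.\ has the following property.
\begin{quote}
There are vertex disjoint trees $T_1,\dots,T_m$, and sets $V_i^-,V_i^+\subseteq V(T_i)$ of size at least $s$, such that the distance in $T_i$ between $V_i^-$ and $V_i^+$ is at least $(k-2)h$.
\end{quote}
By Theorem \ref{thm:model}, $G_1$ w.h.p.\ has this property too.

\medskip\noindent\textbf{Joining the trees with $G_2$.}
Fix such trees in $G_1$. Define a digraph on $[m]$ with an arc from $i$ to $j\neq i$ whenever $G_2$ has an edge between $V_i^+$ and $V_j^-$. Let $t=\lceil\delta m\rceil$. For disjoint $I,I'\subseteq[m]$ of size $t$, the probability that there is no arc from $I$ to $I'$ is at most
\[
\exp\Big(-\frac{\delta\e}{n}(\delta ms)^2\Big)=\exp\Big(-\frac{\delta^3k^4m^2}{9\e^3n}\Big)\leq\exp\Big(-\frac{\delta^3km}{18}\Big)\leq e^{-2m}.
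\]
There are at most $4^m$ pairs $(I,I')$, and $m\to\infty$. So w.h.p.\ Lemma \ref{lem:dfs} gives a directed cycle through at least $m-4t$ indices. For each of its arcs take a corresponding edge of $G_2$. Inside each tree that it visits, join the entry vertex to the exit vertex by the path in that tree. The result is a cycle in $G_1\cup G_2$ of length at least
\[
(m-4t)(k-2)h=(c^*-O(\delta))\e^2n.
\]
This proves \eqref{eq:goal} and the theorem. \qed

\section{Concluding Remarks}

The proof rests on the fact that, in a cubic graph, being a union of disjoint cycles is a parity condition. For fixed $c>1$, a positive fraction of the kernel of $G(n,c/n)$ has degree at least $4$. A subgraph with even degrees may then pass through a vertex twice, so parity rounding is no longer enough. Since Theorem \ref{thm:sharp} gives the leading term as $c\to1$, it is natural to ask for the next one.

\begin{question}
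Is there a constant $c'$ such that, for small fixed $\e>0$, w.h.p.\ $L(G(n,(1+\e)/n))=(c^*\e^2+c'\e^3+O(\e^4))n$? If so, what is its value?
\end{question}

\appendix

\section{Proof of Theorem \ref{thm:sharp}}\label{app:upper}

The lower bound follows from Theorem \ref{thm:main}. For the upper bound we use the variables $X_{uv}$ to split the weight of each edge between its two ends. This is a standard way to turn messages into a dual certificate (compare \cite{Ald01,WJW}).

For an edge $e=uv$ of $\T$ let $z_{v,e}=w_e-X_{uv}+X_{vu}$, so that $z_{u,e}+z_{v,e}=2w_e$. Let $\Psi(z_v)$ be the maximum of $\sum_{e\in Q}z_{v,e}$ over all sets $Q$ of zero or two edges at $v$.

\begin{claim}\label{cl:max}
Almost surely this maximum is attained by the set of edges at $v$ that are not in $J^*$.
\end{claim}

\begin{proof}
In the notation of the proof of Lemma \ref{lem:tree}(b), $z_{v,e_i}=Y_i+Y_j\circ Y_l$. Negating two of the $Y_i$ negates the two corresponding values $z_{v,e_i}$ and switches whether each of those two edges lies in $J^*$. This does not affect the truth of the claim, so we may assume that $|Y_1|<Y_2<Y_3$. Then $0<z_{v,e_1}=z_{v,e_2}<z_{v,e_3}$, and the edges not in $J^*$ are $e_2$ and $e_3$.
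\end{proof}

By Claim \ref{cl:max} and the symmetry between the two ends of an edge,
\[
\E\Psi(z_v)=3\,\E[z_{v,e}\I(e\notin J^*)]=3\,\E[w_e\I(e\notin J^*)]=3(1-\beta).
\]
Let $z^r_{v,e}$ be the conditional expectation of $z_{v,e}$ given the weights in the $r$-neighbourhood of $e$. Then $z^r_{u,e}+z^r_{v,e}=2w_e$, and $z^r_{v,e}\to\E[z_{v,e}\mid w]$ in $L^2$ as $r\to\infty$. The function $\Psi$ is convex and Lipschitz. So by Jensen's inequality, for any $\delta>0$ we can fix $r$ with $\E\Psi(z_v^r)\leq3(1-\beta)+\delta$.

As in Section \ref{sub:heavy}, copy $z^r$ to the edges of $\cK$ whose $r$-neighbourhood is tree-like. For every other edge $e$ let $z^r_{v,e}=w_e$ at both ends. Let $V_0$ be the set of vertices whose $(r+1)$-neighbourhood is tree-like. Counting loops twice, every cycle $C$ of $\cK$ satisfies
\[
2w(C)=\sum_{v\in V}\ \sum_{e\in C:\,v\in e}z^r_{v,e}\leq\sum_{v\in V_0}\Psi(z_v^r)+\sum_{v\notin V_0}\ \sum_{e:\,v\in e}|z^r_{v,e}|.
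\]
By Chebyshev's inequality, the first sum on the right is w.h.p.\ at most $(3(1-\beta)+2\delta)N$. Since $\e\to0$, \eqref{eq:size} and Lemma \ref{lem:treelike} show that the second sum w.h.p.\ has $o(N)$ terms. These terms have bounded expectation, so the sum is w.h.p.\ $o(N)$.

The cycle of $H$ that corresponds to $C$ has length at most $w(C)/\lambda+N$. Hence w.h.p.\ $L(H)\leq(c^*+O(\delta))\e^2n$. By Theorem \ref{thm:model}, the same bound holds for the largest component of $G(n,(1+\e)/n)$. Finally, \L{}uczak \cite{Luc} showed that the longest cycle outside the largest component has length w.h.p.\ at most $\omega/\e$, for any $\omega\to\infty$. With $\omega=(\e^3n)^{1/2}$ this is $o(\e^2n)$. Since $\delta$ is arbitrary, the theorem follows. \qed

\end{document}
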